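\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\gh}{\mathfrak g}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\capa}{cap}

\title{The third-order phase transition in \\ high-dimensional percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

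\begin{abstract}
We study the free energy $\kappa(p)$, or number of clusters per vertex, of Bernoulli percolation on $\Zd$.
For the nearest-neighbour model in $d\ge 11$ and for sufficiently spread-out models in $d>6$, we prove that $\kappa$ is twice continuously differentiable at $p_c$ and that its third derivative has finite, unequal one-sided limits there.
Thus $\kappa$ is singular at $p_c$, and the specific heat exponent takes its mean-field value $\alpha=-1$.
The jump is $B^2/\Gamma$, where $B$ and $\Gamma$ are the amplitudes of the percolation probability and of the susceptibility.
The proof starts from the $|x|^{-(d-2)}$ decay of the critical two-point function, derives the mean-field equation of state below $p_c$, and continues it analytically through the critical point.
\end{abstract}

\section{Introduction and results}

Bernoulli bond percolation is the random subgraph of $\Zd$ in which each edge is kept, independently, with probability $p$.
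For $d\ge2$ an infinite cluster appears at a critical value $p_c\in(0,1)$.
The \emph{free energy} of the model is the number of clusters per vertex,
\begin{equation}
\kappa(p)=\E_p\big[\,|K|^{-1}\big],
\end{equation}
where $K$ is the cluster of the origin and $1/\infty=0$.
In thermodynamics, a phase transition is by definition a singularity of the free energy.
Sykes and Essam \cite{SE64} obtained their predictions for planar critical points in 1964 by assuming that $\kappa$ is singular at $p_c$ and nowhere else.

The behaviour near $p_c$ is described by critical exponents, which above six dimensions should agree with those of percolation on a tree.
In the dimensions reached by the lace expansion \cite{HS90,FH17}, this is known for $\gamma$ \cite{AN84}, for $\beta$ and $\delta$ \cite{BA91}, for $\Delta$ \cite{Ngu87}, for $\nu$ \cite{Har90}, for $\eta$ \cite{HHS03,Har08}, and for the one-arm exponents \cite{KN09,KN11}.
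Dickson and Liu \cite{DL25} recently shortened the proof that $\eta=0$ and extended it to continuum percolation.
Since then, $\eta=0$ has been used to find the scaling limit of critical clusters \cite{BH26} and the exponent of the supercritical diffusivity \cite{GHL26}.
This paper concerns the classical exponent that is missing from the list, the specific heat exponent $\alpha$.
It is defined by
\begin{equation}
|\kappa'''(p)|\approx |p-p_c|^{-1-\alpha}\qquad(p\to p_c),
\end{equation}
and the accompanying conjecture is that $\kappa$ is twice but not three times differentiable at $p_c$; see \cite[Chapter~9]{Kes82} and \cite[Chapters~4 and~9]{Gri99}.
On a tree, $\kappa'''$ is bounded and has a jump, so $\alpha=-1$.
We prove that the same happens on $\Zd$ in high dimensions, and we compute the jump.

Most earlier results on $\kappa$ establish regularity.
The function is smooth away from $p_c$ \cite{Kes81,Gri99} and continuously differentiable everywhere \cite{AKN87}.
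In the plane it is twice differentiable \cite{Kes82}, and a preprint of Zhang \cite{Zha17} addresses the third derivative on the triangular lattice.
Yang and Zhang \cite{YZ92} showed that any given left derivative at $p_c$ is finite once $d$ is large enough.
For $d\ge3$ we know of no earlier proof that $\kappa$ has a singularity of any kind at $p_c$.

There are two obstacles.
Term-by-term estimates give only a logarithmically divergent bound on $\kappa'''$, so cancellations must be identified.
Also, the jump involves both sides of $p_c$, and the lace expansion is not available above $p_c$.
Our approach is to do all exact computations below $p_c$.
After rescaling, the magnetisation is analytic in $p$ on a complex strip of fixed width, so its subcritical scaling limit determines its supercritical one.
The only further information needed above $p_c$ is a crude bound on large finite clusters.

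\medskip\noindent
{\bf Notation.}
We set $\jb x=1\vee\|x\|_\infty$ and $\Lambda_r=[-r,r]^d\cap\Zd$.
The relation $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$.
Constants $c,C>0$ may change between occurrences, and they depend only on the graph and on their subscripts.
For an oriented edge we write $e=(e^-,e^+)$, and $\partial S$ is the set of oriented edges with $e^-\in S$ and $e^+\notin S$.
An edge \emph{touches} $S$ if it has an endpoint in $S$.

\subsection{The model and main result}

Fix an integer $L\ge1$, and write $x\sim y$ if $x,y\in\Zd$ and $0<\|x-y\|_1\le L$.
Let $\Omega$ be the degree of this graph.
The case $L=1$ is the nearest-neighbour model.
Under $\P_p$, edges are open independently with probability $p$.
The two-point function, susceptibility, percolation probability and magnetisation are
\begin{equation}
\tau_p(x)=\P_p(0\conn x),\quad \chi(p)=\E_p|K|,\quad \theta(p)=\P_p(|K|=\infty),\quad
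M(p,h)=1-\E_p e^{-h|K|},
\end{equation}
where $h>0$. We abbreviate $\tau=\tau_{p_c}$. The following assumption is in force throughout.

\begin{assumption}\label{ass}
The dimension satisfies $d>6$, and $\tau(x)\asymp\jb x^{-(d-2)}$.
\end{assumption}

Assumption~\ref{ass} holds for $L=1$ and $d\ge11$ \cite{Har08,FH17,DL25}, and for every $d>6$ when $L$ is sufficiently large \cite{HHS03}.
In those cases our main result is unconditional.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, the limits
\begin{equation}
B=\lim_{\eps\downarrow0}\frac{\theta(p_c+\eps)}{\eps},\qquad
\Gamma=\lim_{\eps\downarrow0}\eps\chi(p_c-\eps)
\end{equation}
exist in $(0,\infty)$.
In a neighbourhood of $p_c$, the free energy $\kappa$ is $C^2$, and it is $C^3$ except at $p_c$.
Both one-sided limits of $\kappa'''$ at $p_c$ exist and are finite, and
\begin{equation}\label{eq:jump}
\lim_{p\downarrow p_c}\kappa'''(p)-\lim_{p\uparrow p_c}\kappa'''(p)=\frac{B^2}{\Gamma}>0 .
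\end{equation}
In particular, $\kappa$ is not three times differentiable at $p_c$, and $\alpha=-1$.
\end{theorem}

\begin{remark}
It follows that $\kappa(p)$ equals a cubic polynomial plus $\frac{B^2}{6\Gamma}(p-p_c)_+^3+o(|p-p_c|^3)$.
The two amplitudes and the jump depend on the graph, but the relation \eqref{eq:jump} between them does not.
It is a mean-field case of the universal amplitude relations predicted in the physics literature \cite{Aha80}.
For the Erd\H os--R\'enyi graph, parametrised by mean degree, $B=2$, $\Gamma=1$, and the jump is $4$.
The theorem also confirms Rushbrooke's identity $\alpha+2\beta+\gamma=2$ in high dimensions.
\end{remark}

\begin{remark}
The theorem says nothing about $d\le6$, where $\kappa'''$ is expected to diverge.
We expect it to extend to the random connection model, for which the two-point estimate is supplied by \cite{DL25}, but we do not prove this.
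\end{remark}

\subsection{Strategy of proof}

We deduce Theorem~\ref{thm:main} from three propositions and a lemma.
Fix a small $\eps_0\in(0,1)$ such that $I=[p_c-2\eps_0,p_c+2\eps_0]\subset(0,1)$.
The first proposition treats the left-hand limit. It is a version of the result of \cite{YZ92} with an explicit range of dimensions.

\begin{proposition}\label{prop:left}
For every integer $0\le k<d/2$, and in particular for $k=3$, the derivative $\kappa^{(k)}(p)$ has a finite limit as $p\uparrow p_c$.
\end{proposition}

The second says that finite clusters of volume much larger than $|p-p_c|^{-2}$ are negligible.
For $p>p_c$, such bounds are known on nonamenable graphs with a mean-field condition \cite{Hut22a}; see \cite{GHL26} for a discussion of the problem on $\Zd$.
We prove only what we need. Any positive power in place of $\frac14$ would suffice.

\begin{proposition}\label{prop:finite}
If $\eps_0$ is small enough, then for all $p\in I$ and $n\ge1$,
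\begin{equation}\label{eq:finite}
\P_p(n\le|K|<\infty)\lesssim n^{-1/2}\big(1+n(p-p_c)^2\big)^{-1/4}.
\end{equation}
\end{proposition}

The third is the mean-field equation of state. Define the rescaled magnetisation
\begin{equation}
m_\eps(t,s)=\eps^{-1}M(p_c+t\eps,s\eps^2)\qquad(t\in\R,\ s>0).
\end{equation}

\begin{proposition}\label{prop:state}
There are $B,\Gamma\in(0,\infty)$ such that $\eps\chi(p_c-\eps)\to\Gamma$ as $\eps\downarrow0$, and such that, with
\begin{equation}\label{eq:m}
m(t,s)=\tfrac12\Big(Bt+\sqrt{B^2t^2+4B\Gamma s}\Big),
\end{equation}
we have $\partial_t^km_\eps\to\partial_t^km$ as $\eps\downarrow0$ for every $k\ge0$.
The convergence is pointwise, and it is bounded on compact subsets of $\R\times(0,\infty)$.
\end{proposition}

The case $t=0$, $k=0$ was proved with the lace expansion by Hara and Slade \cite{HS00}, for large $d$ or large $L$.
Other recent approaches to sharp mean-field estimates are in \cite{BH26,Bla26}.

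The lemma turns bounds on probabilities into bounds on their derivatives.
A function $F$ of the configuration has \emph{depth at most $n$} if some deterministic rule computes it by examining at most $n$ edges in turn, each chosen according to the previous answers.
Then $\E_pF$ is a polynomial in $p$, and we write $\E_zF$ for its value at a complex number $z$.

\begin{lemma}\label{lem:depth}
Let $F$ have depth at most $n$, with $n\ge1$.
\begin{enumerate}
\item[(i)] For $p\in I$ and $\sigma\in\R$, $\ |\E_{p+i\sigma}F|\le e^{C\sigma^2n}\,\E_p|F|$.
\item[(ii)] For $|p-p_c|\le\eps_0$ and $k\ge0$, $\ |\partial_p^k\E_pF|\le C_kn^{k/2}\sup\{\E_{p'}|F|:|p'-p|\le\eps_0n^{-1/2}\}$.
\item[(iii)] If $F$ is an indicator, $\zeta\in(0,1)$, and $p,p'\in I$ satisfy $|p-p'|\le n^{-1/2}$, then $\E_{p'}F\le C_\zeta(\E_pF)^\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $B$ and $\Gamma$ from Proposition~\ref{prop:state}.
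By \eqref{eq:finite},
\[
0\le M(p,h)-\theta(p)=\E_p\big[1-e^{-h|K|};|K|<\infty\big]\lesssim\sqrt h .
\]
Thus $|m_\eps(1,s)-\theta(p_c+\eps)/\eps|\lesssim\sqrt s$.
Letting $\eps\downarrow0$ and then $s\downarrow0$ gives $\theta(p_c+\eps)/\eps\to B$.

For any function $\phi$ on the positive integers, $\phi(|K|)\mathbf 1\{n\le|K|<2n\}$ has depth at most $2\Omega n$.
Changing $p$ by at most $n^{-1/2}$ changes $1+n(p-p_c)^2$ by a bounded factor.
Hence Lemma~\ref{lem:depth}(ii) and \eqref{eq:finite} give, for $|p-p_c|\le\eps_0$,
\begin{equation}\label{eq:block}
\big|\partial_p^k\,\E_p[\phi(|K|);n\le|K|<2n]\big|
\le C_k\,n^{(k-1)/2}\big(1+n(p-p_c)^2\big)^{-1/4}\max_{[n,2n)}|\phi| .
\end{equation}
We take $\phi(j)=1/j$ and sum over $n\in\mathcal D=\{1,2,4,\dots\}$.
The series converges uniformly for $k\le2$, and locally uniformly in $p\ne p_c$ for $k=3$.
This proves the differentiability claims.

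By Proposition~\ref{prop:left}, it remains to show that $\kappa'''(p_c+\eps)-\kappa'''(p_c-\eps)\to B^2/\Gamma$.
Fix $0<s_0<1<s_1$ and put $h_i=s_i\eps^2$. We split
\begin{equation}
\kappa(p)=\kappa_0(p)+\int_{h_0}^{h_1}\big(1-M(p,h)\big)\,dh+\kappa_1(p),
\qquad
\kappa_0=\E_p\frac{1-e^{-h_0|K|}}{|K|},\quad \kappa_1=\E_p\frac{e^{-h_1|K|}}{|K|},
\end{equation}
and differentiate in $p$ with $h_0,h_1$ held fixed. By \eqref{eq:block},
\begin{align}
|\kappa_0'''(p_c\pm\eps)|&\lesssim\sum_{n\in\mathcal D}(1\wedge s_0n\eps^2)(n\eps^2)^{-1/4}\lesssim s_0^{1/4},\\
|\kappa_1'''(p_c+\eps)-\kappa_1'''(p_c-\eps)|&\le2\eps\sup_{|p-p_c|\le\eps}|\kappa_1^{(4)}(p)|
\lesssim\eps\sum_{n\in\mathcal D}n^{1/2}e^{-h_1n}\lesssim s_1^{-1/2}.
\end{align}
Therefore
\begin{equation}
\kappa'''(p_c+\eps)-\kappa'''(p_c-\eps)
=\int_{s_0}^{s_1}\big[\partial_t^3m_\eps(-1,s)-\partial_t^3m_\eps(1,s)\big]\,ds+O(s_0^{1/4}+s_1^{-1/2}).
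\end{equation}
We let $\eps\downarrow0$ using Proposition~\ref{prop:state}, and then let $s_0\downarrow0$ and $s_1\uparrow\infty$.
With $b=4B\Gamma s$, we have $\partial_t^3m=-\frac32B^4bt\,(B^2t^2+b)^{-5/2}$, so the limit is
\begin{equation}
\frac{3B^4}{4B\Gamma}\int_0^\infty\frac{b\,db}{(B^2+b)^{5/2}}=\frac{3B^3}{4\Gamma}\cdot\frac4{3B}=\frac{B^2}\Gamma .
\end{equation}
This is \eqref{eq:jump}.
\end{proof}

\subsection{Organisation}

Section~\ref{sec:derivative} lists the known estimates that we use, and proves Lemma~\ref{lem:depth} and Proposition~\ref{prop:left}.
Section~\ref{sec:finite} proves Proposition~\ref{prop:finite} by comparing the volume of a cluster with its capacity.
Section~\ref{sec:state} proves Proposition~\ref{prop:state} and is independent of Section~\ref{sec:finite}.

\section{Derivative estimates}\label{sec:derivative}

\subsection{Known bounds}

We use the BK inequality freely \cite[Chapter~2]{Gri99}.
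To compare parameters we use the standard coupling: edges carry independent uniform labels in $[0,1]$, and an edge is $p$-open if its label is at most $p$.
For $Y,A\subset\Zd$, let $K(Y,A)$ be the set of vertices joined to $Y$ by an open path with no vertex in $A$. We call it the cluster of $Y$ \emph{off} $A$.
We write $K(y,A)$ when $Y=\{y\}$, so $K(y,A)=\varnothing$ for $y\in A$.
A subscript on $K$ indicates the parameter in the coupling.

Assumption~\ref{ass} and the usual convolution estimate give
\begin{equation}\label{eq:conv}
\tau^{*j}(x)\lesssim\jb x^{2j-d}\quad(2j<d),\qquad
\sum_{x\notin\Lambda_r}\tau(x)\tau^{*2}(x)\lesssim r^{6-d}\le r^{-1}\quad (r\ge1).
\end{equation}
In particular the triangle condition holds. From \cite{AN84} we have, for $p<p_c$,
\begin{gather}
\label{eq:chi}
\chi(p)\asymp(p_c-p)^{-1},\qquad \E_p|K|^j\le C_j\chi(p)^{2j-1},\\
\label{eq:tree}
\P_p\big(x,x'\in K(y,A)\big)\le\sum_v\P_p\big(v\in K(y,A)\big)\,\tau_p(x-v)\,\tau_p(x'-v).
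\end{gather}
The tree-graph bound \eqref{eq:tree} is a direct consequence of BK and holds for every $p$.
From \cite{BA91} we have $M(p_c,h)\lesssim\sqrt h$.
From \cite{AB87} we have, for $p\in I$,
\begin{equation}\label{eq:AB}
\theta(p)\gtrsim p-p_c,\qquad \partial_pM\lesssim M\,\partial_hM .
\end{equation}
Concavity gives $h\partial_hM\le M$, so $\partial_p(1/M)\ge-C/h$.
Integrating from $p_c$ shows that $M(p,h)\lesssim\sqrt h$ whenever $p-p_c\le c\sqrt h$.
By monotonicity in $h$ it follows that, for $p\in I$,
\begin{equation}\label{eq:Mbound}
M(p,h)\lesssim\sqrt h+(p-p_c)_+,\qquad \P_p(|K|\ge n)\lesssim n^{-1/2}+(p-p_c)_+ .
\end{equation}

Let $\mathrm{dist}$ be the graph distance in the open subgraph.
The intrinsic one-arm bound of \cite{KN09} states that, uniformly over all subgraphs $G$ of the lattice,
\begin{equation}\label{eq:KN}
\P_{p_c}\big(\text{in percolation on $G$, some $x$ has }\mathrm{dist}(0,x)=r\big)\lesssim1/r .
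\end{equation}
Finally, Russo's formula and translation invariance give the identities \cite{AKN87,AN84}
\begin{equation}\label{eq:russo}
\kappa'(p)=-\frac1{2(1-p)}\sum_{y\sim0}\big(1-\tau_p(y)\big),\qquad
\chi'(p)=\frac1{1-p}\sum_{y\sim0}\E_p\big[|K|\,\chi_p(y,K)\big]
\end{equation}
for $p<p_c$, where $\chi_p(y,A)=\E_p|K(y,A)|$.

\subsection{Proof of Lemma~\ref{lem:depth}}

The use of complex $p$ goes back to \cite{Kes81}, and changes of measure of the kind in (iii) go back to \cite{AKN87,New86}.

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Summing over the possible sequences of answers gives $\E_zF=\sum F\,z^a(1-z)^b$, where $a$ and $b$ count the open and closed answers and $a+b\le n$.
For $z=p+i\sigma$ we have $|z|\le pe^{\sigma^2/(2p^2)}$, and similarly for $|1-z|$. This gives (i).
Part (ii) follows from (i) and Cauchy's estimate on the circle of radius $\eps_0n^{-1/2}$ about $p$.

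For (iii), let $R$ be the likelihood ratio of the sequence of answers under $\P_{p'}$ relative to $\P_p$, and let $r=1/(1-\zeta)$.
Each answer multiplies the conditional mean of $R^r$ by
\[
p(p'/p)^r+(1-p)\big((1-p')/(1-p)\big)^r\le1+C_\zeta(p-p')^2 .
\]
Hence $\E_pR^r\le e^{C_\zeta}$, and H\"older's inequality applied to $\E_{p'}F=\E_p[RF]$ gives the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:left}}

\begin{proof}[Proof of Proposition~\ref{prop:left}]
Let $k\ge3$ be the largest integer below $d/2$, and fix $y\sim0$.
By \eqref{eq:russo}, it suffices to show that $\tau_p(y)$ is $C^{k-1}$ on $[p_c-\eps_0,p_c]$.
Let $\mathcal M_n$ be the event that $y$ is among the first $n$ vertices found by a breadth-first exploration of $K$, and let $\mathcal A_n=\mathcal M_{2n}\setminus\mathcal M_n$.
The indicator of $\mathcal A_n$ has depth at most $2\Omega n$, and
\begin{equation}\label{eq:tauseries}
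\tau_p(y)=\sum_{n\in\mathcal D}\P_p(\mathcal A_n).
\end{equation}
Let $N_\ell=\#\{x:\mathrm{dist}(0,x)\le\ell\}$.
On $\mathcal A_n$, either $N_\ell>n$ or there is an open self-avoiding path from $0$ to $y$ with more than $\ell$ edges.
Both events are increasing, and we bound them at $p_c$, for large $\ell$.

Delete each open edge independently with probability $1/\ell$.
Any $j$ vertices counted by $N_\ell$ all remain connected to $0$ with probability at least $(1-1/\ell)^{j\ell}\ge4^{-j}$.
By \eqref{eq:chi},
\begin{equation}
\E_{p_c}N_\ell^j\le4^j\,\E_{p_c(1-1/\ell)}|K|^j\le C_j\ell^{2j}.
\end{equation}

Next choose $R\asymp\ell^{1/d}$ with $|\Lambda_R|\le\ell/2$.
A self-avoiding path with more than $\ell$ edges has at least $\ell/2$ vertices outside $\Lambda_R$.
So a long open path from $0$ to $y$ yields at least $c\ell^{k-1}$ tuples $(x_1,\dots,x_{k-1})$ with $x_1\notin\Lambda_R$ for which $0\conn x_1$, $x_1\conn x_2$, \dots, $x_{k-1}\conn y$ occur disjointly.
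By BK and \eqref{eq:conv}, the expected number of such tuples is at most
\[
\sum_{x\notin\Lambda_R}\tau(x)\,\tau^{*(k-1)}(y-x)\lesssim R^{2k-d}\le R^{-1}.
\]
By Markov's inequality, for all $p\le p_c$,
\begin{equation}
\P_p(\mathcal A_n)\le C_j(\ell^2/n)^j+C\ell^{-(k-1)-1/d}.
\end{equation}
We take $\ell=\lceil n^{1/2-\delta}\rceil$ with $\delta$ small, and then $j$ large.
This gives $\P_p(\mathcal A_n)\lesssim n^{-(k-1)/2-2\delta'}$ for some $\delta'>0$.
By Lemma~\ref{lem:depth}(iii) with $\zeta$ close to $1$, the bound $\P_p(\mathcal A_n)\lesssim n^{-(k-1)/2-\delta'}$ holds for all $p\le p_c+\eps_0(2\Omega n)^{-1/2}$.
By Lemma~\ref{lem:depth}(ii), the derivatives of $\P_p(\mathcal A_n)$ of order at most $k-1$ are $O(n^{-\delta'})$, uniformly on $[p_c-\eps_0,p_c]$.
So \eqref{eq:tauseries} converges in $C^{k-1}$ on this interval.
\end{proof}

\section{Proof of Proposition~\ref{prop:finite}}\label{sec:finite}

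We first show that a finite supercritical cluster rarely has large capacity, and then that a cluster of small capacity rarely has large volume.
In this section $\eps>0$ is sufficiently small and, until the final proof, $p=p_c+\eps$.

Let $g(x)\asymp\jb x^{2-d}$ be the Green function of simple random walk on $\Zd$.
We use the following standard facts (see \cite[Chapter~6]{LL10}).
A finite set $A$ carries an equilibrium measure $\mu_A\ge0$ whose potential $g*\mu_A$ is at most $1$ everywhere and equals $1$ on $A$.
Its total mass $\capa(A)$ is monotone and subadditive in $A$, and $c|A|^{1-2/d}\le\capa(A)\le|A|$.
Since $g$ is positive definite, every $\mu$ supported on $A$ satisfies
\begin{equation}\label{eq:var}
\capa(A)\ge2\sum_x\mu(x)-\sum_{x,x'}\mu(x)g(x-x')\mu(x').
\end{equation}

\subsection{Capacity of a finite cluster}

The first lemma uses a splitting by path length similar to those in \cite{Hut22a,HMS23}.

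\begin{lemma}\label{lem:tausuper}
We have $\tau_{p_c+\eps}(x)\lesssim g(x)+\eps^2$.
\end{lemma}

\begin{proof}
Let $r=\lceil1/\eps\rceil$.
Given the $p$-open edges, a chosen open path of length at most $2r$ is $p_c$-open with probability at least $(p_c/p)^{2r}\ge c$.
Hence $\P_p(\mathrm{dist}(0,x)\le2r)\lesssim\tau(x)$.
A geodesic that survives this thinning is still a geodesic, so \eqref{eq:KN} also holds at $p$ for this $r$.
If $2r<\mathrm{dist}(0,x)<\infty$, then the intrinsic balls of radius $r$ about $0$ and $x$ are disjoint, and both reach distance $r$.
We explore the first ball and apply \eqref{eq:KN} at $x$ in its complement. The probability is $O(r^{-2})$.
\end{proof}

The next proof conditions on the infinite cluster at a smaller parameter and counts the edges that lead to it, in the spirit of \cite{HP99,DERST26}.
The lower bound on the mean of that count is related to an argument in \cite{Hut22b}.

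\begin{lemma}\label{lem:cap}
For $t\ge4$, $\ \P_p\big(|K|<\infty,\ \capa(K)\ge t\eps^{-2}\big)\lesssim\eps e^{-c\sqrt t}$.
\end{lemma}

\begin{proof}
Let $\eps'=\eps/\sqrt t$ and $p'=p_c+\eps'$, and define $\lambda$ by $e^\lambda=(1-p')/(1-p)$. Then $\lambda\ge p-p'\ge\eps/2$.
Let $\mathcal I$ be the set of vertices in infinite $p'$-clusters.
When $K=K_p$ is finite, let $T$ be the number of lattice edges between $K$ and $\mathcal I$.

Condition on which edges are $p'$-open, and on the labels of all edges not touching $\mathcal I$.
Suppose $0\notin\mathcal I$.
This information determines $K^*=K_p(0,\mathcal I)$, and the edges between $K^*$ and $\mathcal I$ are $p$-closed independently with probability $e^{-\lambda}$.
The cluster $K$ is finite exactly when $K^*$ is finite and all these edges are $p$-closed, and then $K=K^*$.
Therefore $\E[e^{\lambda T};|K|<\infty]\le1$, and by \eqref{eq:Mbound},
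\begin{equation}\label{eq:touch}
\E\big[e^{\lambda T}-1;|K|<\infty\big]\le\theta(p)\lesssim\eps .
\end{equation}

For finite $S$, the event $\{K=S\}$ depends only on edges touching $S$, so
\[
\E[T\mid K=S]=\Phi(S):=\sum_{e\in\partial S}\P_{p'}\big(|K(e^+,S)|=\infty\big).
\]
Let $x\in S$. We cut an infinite $p'$-open path from $x$ at its last visit to $S$ and apply BK, to get
\[
\theta(p')\le\sum_{e\in\partial S}\tau_{p'}(e^--x)\,\P_{p'}\big(|K(e^+,S)|=\infty\big).
\]
Summing against $\mu_S(x)$, and using Lemma~\ref{lem:tausuper} and \eqref{eq:AB}, we obtain
$\eps'\capa(S)\lesssim(1+\eps'^2\capa(S))\,\Phi(S)$.
If $\capa(S)\ge t\eps^{-2}=\eps'^{-2}$, this gives $\Phi(S)\ge c/\eps'$ and so $\lambda\Phi(S)\ge c\sqrt t$.
By Jensen's inequality, $\E[e^{\lambda T}-1\mid K=S]\ge e^{c\sqrt t}-1$ for all such $S$.
The lemma now follows from \eqref{eq:touch}.
\end{proof}

\subsection{From capacity to volume}

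\begin{lemma}\label{lem:vol}
There is $t_0\ge4$ such that, for $t_0\le t\le\eps^{-1/4}$,
\begin{equation}
\E_p\big[|K|;\ |K|<\infty,\ \capa(K)\le t\eps^{-2}\big]\lesssim t/\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $q=p_c-\eps$ and $b=t\eps^{-2}$.
We build $K_p$ out of $q$-clusters.
Start with $A_0=\varnothing$ and $z_1=0$.
At step $i$, let $S_i=K_q(z_i,A_{i-1})$ and $A_i=A_{i-1}\cup S_i$, and reveal the labels of all edges touching $S_i$.
Stop if $\capa(A_i)>b$ or if no $p$-open edge leaves $A_i$.
Otherwise let $z_{i+1}$ be the outer endpoint of the first such edge in a fixed ordering.
Let $N$ be the last step, and let $\mathcal F_i$ be the information after step $i$.
The stopping time $N$ is bounded, because $\capa(A_i)\ge c\,i^{1-2/d}$, and so $\E|A_N|<\infty$.
On the event in the lemma $A_N=K_p$, so it suffices to bound $\E|A_N|$.

Given $\mathcal F_{i-1}$ and $S_i$, each edge from $S_i$ to the complement of $A_i$ is $p$-open with probability $2\eps/(1-q)$.
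Every step after the first uses a different edge of this kind. Hence
\begin{equation}\label{eq:EN}
\E N\le1+C\eps\,\E|A_N| .
\end{equation}
Let $a\in(0,1)$ and $\phi_i=g*\mu_{A_i}$. Taking $\mu=\mu_{A_{i-1}}+a\mathbf 1_{S_i}$ in \eqref{eq:var} gives
\begin{equation}\label{eq:increment}
2a|S_i|\le\capa(A_i)-\capa(A_{i-1})+2a\sum_{x\in S_i}\phi_{i-1}(x)+a^2\sum_{x,x'\in S_i}g(x-x').
\end{equation}
We condition on $\mathcal F_{i-1}$, on the event $\{N\ge i\}$.
Edges not touching $A_{i-1}$ are then unexamined.
By \eqref{eq:tree} and \eqref{eq:conv}, the last sum has conditional mean at most $C\chi(q)\lesssim\eps^{-1}$.
For any $\rho\ge1$, the first sum has conditional mean at most
\[
C\sum_xg(x-z_i)\phi_{i-1}(x)\lesssim\rho^2+\rho^{4-d}\capa(A_{i-1}).
\]
Here we used $\phi_{i-1}\le1$ on $z_i+\Lambda_\rho$, and $\sup_y\sum_{x\notin\Lambda_\rho}g(x)g(x-y)\lesssim\rho^{4-d}$ outside it.
Since $\capa(A_{i-1})\le b\le\eps^{-9/4}$ and $d\ge7$, the choice $\rho=b^{1/(d-2)}$ bounds this by $Cb^{2/5}\le C\eps^{-9/10}$.
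Summing \eqref{eq:increment} over $i\le N$ yields
\begin{equation}\label{eq:sumincr}
2a\,\E|A_N|\le\E\capa(A_N)+C(a\eps^{1/10}+a^2)\,\eps^{-1}\E N .
\end{equation}

By subadditivity, $\capa(A_N)\le(|K_p|\wedge2b)+\sum_{i\le N}|S_i|\mathbf 1\{|S_i|>b\}$.
The first term has mean $O(\sqrt b+\eps b)=O(t/\eps)$ by \eqref{eq:Mbound}.
Each summand has conditional mean at most $\E_q|K|^2/b\lesssim1/(t\eps)$ by \eqref{eq:chi}.
With \eqref{eq:EN} and \eqref{eq:sumincr}, this gives
\[
2a\,\E|A_N|\le Ct/\eps+C\big(a\eps^{1/10}+a^2+t^{-1}\big)\,\E|A_N| .
\]
We fix $a$ small, and then take $t_0$ large and $\eps$ small, so that the last coefficient is at most $a$.
Then $\E|A_N|\lesssim t/\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Let $\eps=|p-p_c|$ and $s=n\eps^2$.
If $s\le t_0^4$, then \eqref{eq:finite} follows from \eqref{eq:Mbound}.
For $s>t_0^4$ we must prove the bound $C\eps s^{-3/4}$.
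If $p<p_c$, Markov's inequality gives $\chi(p)/n\lesssim\eps/s$, which suffices. Let $p>p_c$.

If $s\le1/\eps$, we apply Lemmas~\ref{lem:cap} and~\ref{lem:vol} with $t=s^{1/4}$, and get
\[
\P_p(n\le|K|<\infty)\lesssim\eps e^{-c\sqrt t}+\frac t{\eps n}\lesssim\eps s^{-3/4}.
\]
If $s>1/\eps$, then every finite set with at least $n$ vertices has capacity at least
$cn^{5/7}=c\eps^{-2}s^{5/7}\eps^{4/7}\ge cs^{1/7}\eps^{-2}$.
Lemma~\ref{lem:cap} alone then gives the bound $C\eps\exp(-cs^{1/14})$.
\end{proof}

\section{Proof of Proposition~\ref{prop:state}}\label{sec:state}

We use the ghost field representation of $M$ \cite{AB87}.
Add a vertex $\gh$, and join each $x\in\Zd$ to it by an edge that is open with probability $1-e^{-h}$.
A set of vertices is \emph{marked} if one of them has an open edge to $\gh$.
Clusters, and connections between points of $\Zd$, still use lattice edges only.
Thus $M=\P(0\conn\gh)=\P(K\text{ is marked})$.

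Until Section~\ref{sec:continuation} we take $p\le p_c$ and $h>0$.
Unless stated otherwise, \emph{convergence} and $o(1)$ refer to $(p,h)\to(p_c,0)$ in this range.
All clusters are finite and $M\to0$, by \eqref{eq:Mbound}.
Also $h/M\to0$, since $\liminf M/h\ge\E_{p_c}|K|=\infty$ by Fatou's lemma.

The plan is to show that two differential identities, for $\chi$ and for $M$, have asymptotically constant coefficients.

\subsection{A ratio limit}

For finite $Y,A\subset\Zd$ and $y\in\Zd$, define
\begin{equation}
u_{p,h}(Y,A)=\frac{\P(K(Y,A)\text{ is marked})}{M(p,h)}\in[0,|Y|],\qquad V_y(A)=\sum_{a\in A}\tau(a-y).
\end{equation}
If an open self-avoiding path from $y$ to $\gh$ visits $a$, then $y\conn a$ and $a\conn\gh$ occur disjointly. By BK,
\begin{equation}\label{eq:local}
|u_{p,h}(Y,A)-u_{p,h}(Y,A')|\le\sum_{y\in Y}V_y(A\triangle A').
\end{equation}

\begin{lemma}\label{lem:ratio}
For all finite $Y$ and $A$, the ratio $u_{p,h}(Y,A)$ converges to a limit $u(Y,A)$.
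\end{lemma}

This is a form of the existence of the incipient infinite cluster, for which see \cite{HJ04,CCHS25}.
We need it with a ghost field and with $p$ varying, so we give a direct proof.
It follows the classical route from a Harnack inequality to uniqueness of positive harmonic functions.

\begin{definition}
Let $\mathcal H$ be the set of bounded functions $w(y,A)\ge0$, defined for $y\in\Zd$ and finite $A\subset\Zd$, that are invariant under simultaneous translation of $y$ and $A$, obey
\begin{equation}\label{eq:wlocal}
|w(y,A)-w(y,A')|\le C_wV_y(A\triangle A')
\end{equation}
for some constant $C_w$, and satisfy
\begin{equation}\label{eq:harmonic}
w(y,A)=\lim_{\eta\downarrow0}\frac\eta{1-p_c}\,\E_{p_c-\eta}\sum_{e\in\partial S}w(e^+,S\cup A),\qquad S=K(y,A).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:harmonic}
Every pointwise subsequential limit $w$ of the functions $u_{p,h}(y,A)$ belongs to $\mathcal H$.
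\end{lemma}

\begin{proof}
Only \eqref{eq:harmonic} needs proof.
Fix $q=p_c-\eta$, let $p\in(q,p_c]$, and let $S=K_q(y,A)$.
The cluster $K_p(y,A)$ is marked exactly when $S$ is marked, or some $e\in\partial S$ is $p$-open with $K_p(e^+,S\cup A)$ marked.
Given $S$, the edges from $S$ to the complement of $S\cup A$ are $p$-open independently with probability $\pi=(p-q)/(1-q)$, and edges not touching $S$ are unconditioned.
By BK,
\[
\P(x\conn\gh,\ x'\conn\gh)\le M^2+M\tau^{*2}(x-x').
\]
The first two Bonferroni inequalities therefore give
\begin{equation}\label{eq:bonf}
\Big|u_{p,h}(y,A)-\pi\,\E\sum_{e\in\partial S}u_{p,h}(e^+,S\cup A)\Big|
\lesssim\frac hM\chi(q)+\eta^2M\,\E|S|^2+\eta^2\,\E\sum_{x,x'\in S}\jb{x-x'}^{4-d}.
\end{equation}
For fixed $\eta$, the first two terms on the right tend to zero, and we can pass to the limit on the left by dominated convergence.
By \eqref{eq:tree}, the third term is at most
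\[
C\eta^2\chi(q)\sum_z\tau_q(z)\jb z^{6-d}\lesssim\eta\big(|\Lambda_R|+R^{-1}\chi(q)\big)
\]
for every $R\ge1$. So it tends to zero as $\eta\downarrow0$.
Since $\eta\E|S|$ is bounded, we may replace $1-q$ by $1-p_c$, and \eqref{eq:harmonic} follows.
\end{proof}

\begin{lemma}[Harnack inequality]\label{lem:harnack}
If $w,w'\in\mathcal H$ and $w$ is not identically zero, then $w\ge c\,w'$ for some $c=c(w,w')>0$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $w$ and $w'$.
By \eqref{eq:harmonic} and boundedness, $w'(y,A)\le C\liminf_{\eta\downarrow0}\eta\,\E_{p_c-\eta}|K(y,A)|$.
It therefore suffices to prove
\begin{equation}\label{eq:harnackgoal}
w(y,A)\ge c\limsup_{\eta\downarrow0}\eta\,\E_{p_c-\eta}|K(y,A)|
\end{equation}
with $c$ independent of $(y,A)$.
We find one finite pattern on which $w$ is positive, and then insert it at many places in a large cluster.

\smallskip\noindent\emph{Step 1: The pattern.}
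Choose $(y_0,A_0)$ with $w(y_0,A_0)>0$, and consider \eqref{eq:harmonic} for this pair.
The quantity $\eta\,\E|\partial S|$ is bounded, and for each $R$ the terms with $\|e^+-y_0\|_\infty<R$ contribute nothing in the limit.
Hence there is $c_0>0$ with the following property.
For every $R$ there are a finite connected set $S\ni y_0$ and a vertex $z\notin S$ adjacent to $S$, with $\|z-y_0\|_\infty\ge R$ and $w(z,S\cup A_0)\ge4c_0$.
For large $R$, \eqref{eq:wlocal} gives $w(z,S)\ge3c_0$.
So $W=S-z$ is finite and connected, is adjacent to $0$ without containing it, and satisfies
\[
w(0,W)\ge3c_0,\qquad R_1:=\max_{a\in W}\|a\|_\infty\ge R .
\]

Let $r\ge2R_1+2L$, and let $b\in\Lambda_r$ be adjacent to the complement of $\Lambda_r$.
Starting from a point of $W$ of norm $R_1$, go outwards in a straight line to the surface of $\Lambda_r$.
Continue to $b$ by a path of $O(r)$ vertices of $\Lambda_r$, all of norm at least $r/2$.
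Adding these vertices to $W$ gives a connected set $W_b\subset\Lambda_r\setminus\{0\}$ containing $b$, with $V_0(W_b\setminus W)\lesssim R^{3-d}$.
We now fix $R$ so large that $w(0,W_b)\ge2c_0$ for all such $r$ and $b$.

\smallskip\noindent\emph{Step 2: Insertion.}
Let $(y,A)$ be arbitrary, work at $p_c-\eta\in I$, and let $S=K(y,A)$.
Let $X$ be the set of $x$ such that $Q_x=x+\Lambda_r$ is disjoint from $A\cup\{y\}$ and $C_wV_x(A)\le c_0/2$.
The complement of $X$ is finite.
For $x\in X$, let $S^x=K(y,A\cup Q_x)$, and let $G_x$ be the event that some lattice edge joins $S^x$ to $Q_x$ and that $C_wV_x(S^x)\le c_0/2$.

The set $S^x$ does not depend on the edges touching $Q_x$.
On $G_x$, select an edge $f$ from $S^x$ to a vertex $x+b\in Q_x$.
With conditional probability at least $c_r>0$, the open edges touching $Q_x$ are exactly $f$ and the edges with both ends in $x+W_b$.
In that case $S=S^x\cup(x+W_b)$, the vertex $x$ is the head of an edge of $\partial S$, and $w(x,S\cup A)\ge c_0$ by \eqref{eq:wlocal}. Thus
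\begin{equation}\label{eq:insertion}
\E\sum_{e\in\partial S}w(e^+,S\cup A)\ge c_0c_r\sum_{x\in X}\P(G_x).
\end{equation}
The event $G_x$ occurs if $x\in S$ and $C_wV_x(S\setminus Q_x)\le c_0/2$.
By \eqref{eq:tree} and \eqref{eq:conv},
\[
\sum_x\E\big[V_x(S\setminus Q_x);x\in S\big]\le\E|S|\sum_{z\notin\Lambda_r}\tau(z)\tau^{*2}(z)\lesssim r^{-1}\,\E|S| .
\]
By Markov's inequality we can fix $r$, independently of $y$, $A$ and $\eta$, so that $\sum_{x\in X}\P(G_x)\ge\frac12\E|S|-|\Zd\setminus X|$.
Multiplying \eqref{eq:insertion} by $\eta$ and using \eqref{eq:harmonic} gives \eqref{eq:harnackgoal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
First let $Y$ be a single point.
There are countably many pairs $(y,A)$, so every sequence of parameters has a subsequence along which $u_{p,h}$ converges pointwise.
Let $u$ and $u'$ be two such limits. Both lie in $\mathcal H$, and $u(0,\varnothing)=u'(0,\varnothing)=1$.
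Let $\rho\in[0,1]$ be the largest number with $u\ge\rho u'$. Then $u-\rho u'\in\mathcal H$.
If this function were not identically zero, Lemma~\ref{lem:harnack} would contradict the maximality of $\rho$.
So $u=\rho u'$, and the normalisation forces $\rho=1$.

For $Y=\{y_1,\dots,y_k\}$, let $S_i=K(\{y_1,\dots,y_{i-1}\},A)$.
Decomposing according to the first $y_i$ whose cluster is marked gives
\[
u_{p,h}(Y,A)=\sum_{i=1}^k\E_p\big[e^{-h|S_i|}\,u_{p,h}(y_i,A\cup S_i)\big].
\]
Critical clusters are finite, so the law of $S_i$ converges in total variation as $p\uparrow p_c$.
The integrands are bounded and converge pointwise, so the sum converges.
\end{proof}

\subsection{Local limits and double connections}

We will use the following principle several times.
A bounded quantity converges if, for every large $r$, it is within $C/r+o(1)$ of a convergent quantity.
The errors come from the tree-graph bound $\P(a\in K(z,A),\,K(z,A)\text{ marked})\le M\tau^{*2}(a-z)$, which gives
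\begin{equation}\label{eq:far}
\E\big[V_y(K(z,A)\setminus\Lambda_r);\ K(z,A)\text{ is marked}\big]\le C_{y,z}\,M/r .
\end{equation}

\begin{lemma}\label{lem:trace}
Let $A$ be finite. For $i=1,2$, let $z_i\in\Lambda_r$, $Z_i\subset\Lambda_r$ and $K_i=K(z_i,A)$. Then the following converge:
\begin{enumerate}
\item[(i)] $M^{-1}\,\P(K_1\text{ is marked},\ K_1\cap\Lambda_r=Z_1)$;
\item[(ii)] $M^{-2}\,\P(K_1,K_2\text{ are distinct and marked},\ K_1\cap\Lambda_r=Z_1,\ K_2\cap\Lambda_r=Z_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $z_i\in Z_i$, as otherwise the probabilities vanish.
Denote the quantity in (i) by $f(z_1,A,Z_1)$.
Let $\mathcal C$ be the union of all marked clusters off $A$.
By BK, two of these clusters meet $\Lambda_r$ with probability at most $|\Lambda_r|^2M^2$.
For $z\in Z\subset\Lambda_r$, inclusion--exclusion therefore gives
\begin{equation}\label{eq:inclexcl}
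f(z,A,Z)=\frac{\P(\mathcal C\cap\Lambda_r=Z)}M+O_r(M)
=-\sum_{Z'\subset Z}(-1)^{|Z'|}\,u_{p,h}\big((\Lambda_r\setminus Z)\cup Z',A\big)+O_r(M),
\end{equation}
uniformly in $A$. Here we used that the signs sum to zero. Lemma~\ref{lem:ratio} now gives (i).

By conditioning on $K_1$, the quantity in (ii) equals
\[
M^{-1}\,\E\big[f(z_2,A\cup K_1,Z_2);\ K_1\text{ is marked},\ K_1\cap\Lambda_r=Z_1\big].
\]
For $r'>r$, replace $K_1$ by $K_1\cap\Lambda_{r'}$ inside $f$.
By \eqref{eq:inclexcl}, \eqref{eq:local} and \eqref{eq:far}, this causes an error of at most $C_r(1/r'+M)$.
The result is a finite sum of products of quantities of type (i), so it converges. This proves (ii).
\end{proof}

Let $D(y,A)$ be the probability that there are two edge-disjoint open paths from $y$ to $\gh$ that avoid $A$.
As in \eqref{eq:local}, BK gives $D(y,A)\le M^2$ and
\begin{equation}\label{eq:Dlocal}
0\le D(y,A)-D(y,A')\le M^2\,V_y(A'\setminus A)\qquad(A\subset A').
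\end{equation}

\begin{lemma}\label{lem:double}
For every $y$ and finite $A$, the ratio $D(y,A)/M^2$ converges to a limit $D_*(y,A)$.
\end{lemma}

\begin{proof}
Take $\Lambda=\Lambda_R\supset A\cup\{y\}$, and let $J$ be the set of vertices outside $\Lambda$ that are adjacent to it.
Call the clusters off $\Lambda$ \emph{outer clusters}.
For disjoint sets $S_1,S_2$ outside $\Lambda$, let $\mathcal E(S_1,S_2)$ be the following event: there are edge-disjoint open paths $\gamma_1,\gamma_2$ from $y$ such that $\gamma_i$ avoids $A\cup S_1\cup S_2$ until its last step, and this step goes from $\Lambda$ to $S_i$.
Let $\psi_p(S_1,S_2)$ be its probability.
Let $N$ be the number of unordered pairs of distinct marked outer clusters for which $\mathcal E$ occurs.

If $N\ge1$, the double connection occurs.
Conversely, suppose that it occurs along self-avoiding paths $\gamma_1,\gamma_2$.
If neither path steps to $\gh$ from $\Lambda$, and no outer cluster meets both paths, then $N\ge1$: take the outer clusters from which the two paths step to $\gh$, and stop each path when it first enters its own cluster.
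The first exception has probability at most $h|\Lambda|M=o(M^2)$, by BK.
In the second, a shortest path between $\gamma_1$ and $\gamma_2$ inside the outer cluster is edge-disjoint from both.
By BK and \eqref{eq:conv}, this has probability at most
\[
M^2\sum_{a,b\notin\Lambda}\tau(a-y)\tau(b-a)\tau(y-b)\le C_yM^2/R .
\]
Moreover $N\le|J|^2$, and $N\ge2$ requires three marked outer clusters that meet $J$.
So $\E N-\P(N\ge1)=O_R(M^3)$. Altogether,
\begin{equation}
|D(y,A)-\E N|\le\big(C_y/R+o(1)\big)M^2 .
\end{equation}
It remains to show that $\E N/M^2$ converges for fixed $R$.

Put $K_i=K(z_i,\Lambda)$.
The event $\{K_1=S_1,K_2=S_2\}$ and the event $\mathcal E(S_1,S_2)$ depend on disjoint sets of edges. Hence
\begin{equation}
\E N=\frac12\sum_{z_1,z_2\in J}\E\bigg[\frac{\psi_p(K_1,K_2)}{|K_1\cap J|\,|K_2\cap J|};\ K_1,K_2\text{ are distinct and marked}\bigg].
\end{equation}
Let $\Lambda_r\supset J$.
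Replacing each $K_i$ by $K_i\cap\Lambda_r$ changes $\psi_p$ by at most $V_y((K_1\cup K_2)\setminus\Lambda_r)$, because any newly allowed path connects $y$ to that set.
Given one of the two clusters, the other is distinct from it and marked with probability at most $M$.
By \eqref{eq:far}, the replacement therefore changes $\E N$ by at most $C_RM^2/r$.
For fixed sets, $\psi_p\to\psi_{p_c}$ as $p\uparrow p_c$, since $\mathcal E$ is witnessed by finitely many open edges.
Lemma~\ref{lem:trace}(ii) now shows that the modified sum, divided by $M^2$, converges.
\end{proof}

\subsection{The equation of state below $p_c$}

Let $\nu_r(Z)$ be the limit of $M^{-1}\P(K\text{ is marked},\,K\cap\Lambda_r=Z)$, which exists by Lemma~\ref{lem:trace}(i). Define
\begin{equation}
a_r=\frac1{1-p_c}\sum_{y\sim0}\sum_{Z\subset\Lambda_r}\nu_r(Z)\,u(y,Z),\qquad
v_r=\frac{p_c}{1-p_c}\sum_{y\sim0}\sum_{Z\subset\Lambda_r}\nu_r(Z)\,D_*(y,Z).
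\end{equation}
The probability measures $\nu_r$ are consistent, and $u(y,Z)$ and $D_*(y,Z)$ decrease in $Z$.
So $a_r$ and $v_r$ decrease to finite limits $a,v\ge0$.

\subsubsection{Susceptibility}

For fixed $p<p_c$ we have $M\sim h\chi(p)$ as $h\downarrow0$.
Taking this limit first in Lemmas~\ref{lem:ratio} and~\ref{lem:trace}(i) shows that, as $p\uparrow p_c$,
\[
\frac{\chi_p(y,Z)}{\chi(p)}\to u(y,Z),\qquad \frac{\E_p[|K|;K\cap\Lambda_r=Z]}{\chi(p)}\to\nu_r(Z).
\]
In the same way, $\chi_p(y,\cdot)/\chi(p)$ obeys \eqref{eq:local}, and \eqref{eq:far} becomes
\begin{equation}\label{eq:farchi}
\E_p\big[|K|\,V_y(K\setminus\Lambda_r)\big]\lesssim\chi(p)/r\qquad(y\sim0).
\end{equation}
The second identity in \eqref{eq:russo} now gives $\chi'/\chi^2=a_r+O(1/r)+o(1)$ for every $r$.
Thus $\chi'/\chi^2\to a$.
Integrating up to $p_c$, where $1/\chi$ vanishes, gives $1/\chi(p_c-\eps)=(a+o(1))\eps$.
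By \eqref{eq:chi}, $a>0$. Hence
\begin{equation}\label{eq:Gamma}
\eps\chi(p_c-\eps)\to\Gamma:=1/a\in(0,\infty).
\end{equation}

\subsubsection{Magnetisation}

We use the decomposition at the last pivotal edge, as in \cite{AB87,HS00}.
The probability that $K$ has exactly one open edge to $\gh$ is $(e^h-1)\partial_hM$.
Suppose it has at least two.
Then either $0$ is doubly connected to $\gh$, or there is a last pivotal edge $e$ for $0\conn\gh$, which is a lattice edge.
The second case means precisely that $e$ is open, that the cluster of $0$ without $e$ is unmarked and contains $e^-$, and that $e^+$ is doubly connected to $\gh$ off that cluster.
Closing $e$, summing over $e$, and translating $e^-$ to the origin, we get
\begin{equation}\label{eq:pivotal}
M-(e^h-1)\partial_hM=D(0,\varnothing)+\frac p{1-p}\sum_{y\sim0}\E_p\big[|K|e^{-h|K|}D(y,K)\big].
\end{equation}

Now set $p=p_c-\eps$ and $h=s\eps^2$. For $s\ge0$ and $Z\subset\Lambda_r$, let
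\[
f_\eps(s)=\eps^{-1}\E_p\big[1-e^{-h|K|}\big],\qquad
f_\eps^Z(s)=\eps^{-1}\E_p\big[1-e^{-h|K|};K\cap\Lambda_r=Z\big].
\]
By \eqref{eq:chi}, the first two derivatives of these functions are bounded uniformly in $\eps$ and $s$.
So every sequence $\eps\downarrow0$ has a subsequence along which $f_\eps$ converges in $C^1_{\rm loc}[0,\infty)$.
The limit $f$ is nondecreasing, with $f(0)=0$ and, by \eqref{eq:Gamma}, $f'(0)=\Gamma$.
Along the subsequence $f^Z_\eps\to\nu_r(Z)f$ pointwise.
The bound on second derivatives then implies
\[
\eps\,\E_p\big[|K|e^{-h|K|};K\cap\Lambda_r=Z\big]=(f_\eps^Z)'(s)\to\nu_r(Z)f'(s).
\]

Fix $s>0$ and divide \eqref{eq:pivotal} by $\eps$.
The left side tends to $f-sf'$.
The first term on the right is at most $M^2/\eps$, which tends to zero.
In the second term, replacing $D(y,K)$ by $D(y,K\cap\Lambda_r)$ costs at most $CM^2\chi(p)/(\eps r)\le C_s/r$, by \eqref{eq:Dlocal} and \eqref{eq:farchi}.
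After this replacement, the term tends to $v_rf^2f'$ by Lemma~\ref{lem:double}.
Letting $r\to\infty$, we obtain
\begin{equation}
f-sf'=vf^2f' .
\end{equation}
Since $f>0$ on $(0,\infty)$, this says $(s/f)'=vf'$.
Also $s/f\to1/\Gamma$ as $s\downarrow0$, so $s=f/\Gamma+vf^2$.
By \eqref{eq:Mbound}, $f\lesssim\sqrt s$, and this forces $v>0$.

Define $B=1/(v\Gamma)$. Then $f(s)=m(-1,s)$, with $m$ as in \eqref{eq:m}.
The limit does not depend on the subsequence, so $m_\eps(-1,s)\to m(-1,s)$.
Replacing $\eps$ by $|t|\eps$ and $s$ by $s/t^2$, we conclude that
\begin{equation}\label{eq:subcritical}
m_\eps(t,s)\to m(t,s)\qquad(t<0,\ s>0).
\end{equation}

\subsection{Continuation through $p_c$}\label{sec:continuation}

\begin{proof}[Proof of Proposition~\ref{prop:state}]
The statement about $\chi$ is \eqref{eq:Gamma}. Write
\[
M(p,h)=(e^h-1)\sum_{n\ge1}e^{-hn}\,\P_p(|K|\ge n).
\]
The indicator of $\{|K|\ge n\}$ has depth at most $\Omega n$.
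By Lemma~\ref{lem:depth}(i), the series converges uniformly when $p$ is replaced by $p+i\sigma$ with $p\in I$ and $|\sigma|\le c\sqrt h$.
For $h\le1$, its sum satisfies
\[
|M(p+i\sigma,h)|\le(e^h-1)\sum_{n\ge1}e^{-hn/2}\,\P_p(|K|\ge n)\lesssim M(p,h/2)\lesssim\sqrt h+|p-p_c|,
\]
by \eqref{eq:Mbound}.
So for any $T>0$ and all small $\eps$, the function $t\mapsto m_\eps(t,s)$ is analytic on the rectangle
\[
\{t\in\mathbb C:\ |\mathrm{Re}\,t|<T,\ |\mathrm{Im}\,t|<c\sqrt s\},
\]
and is bounded there by $C(\sqrt s+T)$.

By \eqref{eq:subcritical}, these functions converge on $(-T,0)$.
By Vitali's theorem, they converge locally uniformly on the rectangle, together with all their derivatives.
The limit is analytic and agrees with $m(\cdot,s)$ on $(-T,0)$.
Since $m(\cdot,s)$ is real analytic on $\R$ for $s>0$, the two agree on $(-T,T)$.
Cauchy's estimate bounds each $\partial_t^km_\eps$ uniformly on compact subsets of $\R\times(0,\infty)$.
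This completes the proof.
\end{proof}

\end{document}
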